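# Finitely generated linear groups of finite cohomological dimension have finite asymptotic dimension

Claude

*Autonomous unpublished manuscript*

This note determines which finitely generated linear groups have finite asymptotic dimension. The answer is a large-scale counterpart of a theorem of Alperin and Shalen [AS].

**Theorem 1.**
*Let $A$ be a commutative ring and $\Gamma$ a finitely generated subgroup of $GL_n(A)$. The following are equivalent:*

1. *$\Gamma$ has finite asymptotic dimension;*
2. *the ranks of the free abelian subgroups of $\Gamma$ are bounded.*

*If $A$ is a field of characteristic zero, they are also equivalent to each of the following:*

3. *the Hirsch lengths of the finitely generated unipotent subgroups of $\Gamma$ are bounded;*
4. *$\Gamma$ has finite virtual cohomological dimension.*

Finiteness was known over fields of positive characteristic [GTY] and over number fields (see [Ji] and the introduction of [GTY]). For transcendental entries in characteristic zero it can fail, as $\mathbb Z\wr\mathbb Z$ shows, and the general result available was finite decomposition complexity [GTY]. Theorem 1 gives finiteness, for instance, for all finitely generated subgroups of compact Lie groups, and for all linear fundamental groups of closed aspherical manifolds. The latter statement is false without linearity [Sap].

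We deduce Theorem 1 from the next result, which builds on the folding argument of Dymara and Schick [DS].

**Theorem 2.**
*Let a countable group $\Gamma$ act by type-preserving automorphisms on a building with finitely generated Weyl group $W$. If the stabilizer of every spherical residue has asymptotic dimension $\le m$, then $\operatorname{asdim}\Gamma\le m+\operatorname{asdim}W$.*

The building may be locally infinite, and the action need not be cocompact. An extension to $CAT(0)$ complexes is given at the end. We also show that the linear groups excluded by Theorem 1 are infinite-dimensional only in a weak sense.

**Theorem 3.**
*Every finitely generated linear group over a field has asymptotic property C.*

Our references are [AB] and [D] for buildings, and [BH] for $CAT(0)$ spaces. For a building $C$ with $W$-valued distance $\delta_C$ we write $|C|$ for its Davis realization, a complete $CAT(0)$ space. Its apartments are isometric copies of the proper space $|W|$. The cone point of a chamber is called its *centre*. Each chamber $B$ determines a *folding map* $\pi\colon|C|\to|W|$, induced by $c\mapsto\delta_C(B,c)$. It is an isometry on every apartment containing $B$.

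A non-empty bounded subset $F$ of a complete $CAT(0)$ space lies in a unique smallest closed ball [II.2.7, BH]. We denote the radius of this ball by $\operatorname{rad}F$ and call its centre the *circumcentre* of $F$. By uniqueness,

$$F\subseteq F'\ \text{ and }\ \operatorname{rad}F=\operatorname{rad}F'\quad\Longrightarrow\quad F\text{ and }F'\text{ have the same circumcentre.}\tag{1}$$

An *$r$-chain* in a (pseudo)metric space $Y$ is a finite sequence with consecutive distances $\le r$. Points joined by an $r$-chain lie in the same *$r$-component*. An *$(r,D)$-colouring* is a colouring in which every monochromatic $r$-chain has diameter $\le D$. Then $\operatorname{asdim}Y\le m$ means that for every $r$ there is an $(r,D)$-colouring with $m+1$ colours, for some $D$. *Asymptotic property C* [Dr] means that for every sequence $0<r_0\le r_1\le\dots$ one can cover $Y$ by finitely many sets $Y_0,Y_1,\dots$ so that the $r_i$-components of $Y_i$ are uniformly bounded.

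Countable groups carry proper left-invariant metrics $d_\Gamma$, which are word metrics in the finitely generated case. We use four known facts.

**(A)** The asymptotic dimension of a countable group is the supremum of those of its finitely generated subgroups. It is subadditive in group extensions. For a finitely generated nilpotent group it equals the Hirsch length. See [BD3], [DrS].

**(B)** A discrete subgroup of a Lie group $G$ with finitely many components has asymptotic dimension $\le\dim G$. See [Corollary 3.6, CG], [Theorem 12, BD3].

**(C)** Let a finitely generated group $\Gamma$ act isometrically on a metric space $X$, and let $x\in X$. If $\Gamma_R=\{g\in\Gamma\mid d(x,gx)\le R\}$ has asymptotic dimension $\le m$ for every $R$, then $\operatorname{asdim}\Gamma\le m+\operatorname{asdim}X$. See [Theorem 2, BD3].

**(D)** Every building satisfies $\operatorname{asdim}|C|=\operatorname{asdim}W<\infty$. See [Theorem 1, DS].

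We begin with the proof of Theorem 1, which rests on a quantitative statement. Let $t=(t_1,\dots,t_k)$ be indeterminates, $k\ge1$. Let $0\ne f\in\mathbb Z[t]$, and let $p_1,\dots,p_q$ be the pairwise non-associate prime factors of $f$ in $\mathbb Z[t]$.

**Claim.** *For every countable group $\Gamma$ and every homomorphism $\sigma\colon\Gamma\to SL_N(\mathbb Z[t,1/f])$, $N\ge2$,*
$$\operatorname{asdim}\Gamma\le (q+1)(N-1)+N^2+\sup\{\operatorname{asdim}U\mid U\le\Gamma,\ \sigma(U)\text{ is unipotent}\}.$$

Assume the Claim, and suppose first that $A$ is a field of characteristic zero. The entries of $\Gamma$ lie in a finite extension of some field $\mathbb Q(t)$. Restrict scalars to $\mathbb Q(t)$, append the inverse determinant as a diagonal entry, and take a common denominator $f$ for the generators. This gives a faithful $\sigma$ as in the Claim, such that $g$ is unipotent whenever $\sigma(g)$ is. By the Claim and (A), conditions 1 and 3 are equivalent. The equivalence of 3 and 4 is the main theorem of [AS].

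Now let $A$ be arbitrary. Condition 1 implies 2 because $\operatorname{asdim}\mathbb Z^a=a$. Conversely, suppose that all free abelian subgroups have rank $\le a$.

Then nilpotent subgroups have asymptotic dimension $\le a(a+1)/2$. Indeed, by (A) and passage to finite index it suffices to consider a finitely generated torsion-free nilpotent subgroup. A maximal abelian normal subgroup of it is isomorphic to $\mathbb Z^b$, with $b\le a$, and is its own centralizer. The quotient is therefore a unipotent subgroup of $GL_b(\mathbb Z)$, and the total Hirsch length is at most $b+b(b-1)/2$.

We may assume that $A$ is finitely generated. It then has finitely many minimal primes $\mathfrak p$, and their intersection $\mathfrak n$ is a nilpotent ideal. Let $\Gamma'$ consist of the elements of $\Gamma$ that are trivial modulo each $\mathfrak p$ with $\operatorname{char}A/\mathfrak p>0$. Finitely generated linear groups over fields of positive characteristic have finite asymptotic dimension [GTY], so $\operatorname{asdim}\Gamma/\Gamma'<\infty$.

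The remaining domains $A/\mathfrak p$ embed in $\mathbb C$. Take the direct sum of the resulting complex representations of $\Gamma$ (a trivial one if there are none), and convert it as above into a homomorphism $\sigma$. Suppose that $U\le\Gamma'$ and that $\sigma(U)$ is unipotent. Then $U$ is unipotent modulo every $\mathfrak p$. By Kolchin's theorem, all products $(u_1-1)\cdots(u_n-1)$ with $u_i\in U$ have entries in $\mathfrak n$. The elements $u-1$ thus generate a nilpotent ring, and $U$ is a nilpotent group. The Claim now gives $\operatorname{asdim}\Gamma'<\infty$, and (A) gives $\operatorname{asdim}\Gamma<\infty$. So the Claim implies Theorem 1.

To prove the Claim we use valuations and traces in the manner of [AS]. Put $K=\mathbb Q(t)$. Let $v_0=-\deg$ be the valuation given by total degree, and let $v_i$ be the $p_i$-adic valuation, $1\le i\le q$. An element of $\mathbb Z[t,1/f]$ on which $v_1,\dots,v_q$ are non-negative is a polynomial. If $v_0$ is non-negative on it too, it is an integer.

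For each $i$, the group $SL_N(K)$ acts in a type-preserving way on the Bruhat–Tits building $C_i$ of $(K,v_i)$. This requires neither completeness of $K$ nor a finite residue field [Section 6.9, AB]. Hence $\Gamma$ acts on the building $C=C_0\times\dots\times C_q$, whose Weyl group is virtually $\mathbb Z^{(q+1)(N-1)}$.

Let $H\le\Gamma$ be the stabilizer of a spherical residue. For each $i$, the group $\sigma(H)$ fixes a homothety class of $v_i$-lattices in $K^N$. As determinants equal $1$, it fixes a lattice. All traces of elements of $\sigma(H)$ are therefore integers. The Claim now follows from Theorem 2, (A) and the next lemma.

**Lemma 1.**
*A subgroup $H\le GL_N(K)$ with integer traces has a normal unipotent subgroup $U$ such that $\operatorname{asdim}H/U\le N^2$.*

Proof. Let $\mathcal O$ be the ring spanned over $\mathbb Z$ by $H$, and consider the two-sided ideal
$$I=\{b\in\mathcal O\mid \operatorname{tr}(bb')=0\text{ for all }b'\in\mathcal O\}.$$
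Choose $h_1,\dots,h_s\in H$ forming a basis of the $K$-span of $H$, so that $s\le N^2$. The map $b\mapsto(\operatorname{tr}bh_i)_i$ sends $\mathcal O$ to $\mathbb Z^s$ and has kernel $I$. Thus the ring $L=\mathcal O/I$ is a free $\mathbb Z$-module of rank $\le N^2$.

Let $U$ be the kernel of $H\to L^\times$. Then $H/U$ is a discrete subgroup of $(L\otimes\mathbb R)^\times$, and (B) gives the bound. If $u\in U$, then $u-1\in I$, so $\operatorname{tr}\bigl((u-1)^j\bigr)=0$ for all $j\ge1$. In characteristic zero this makes $u-1$ nilpotent. QED(Lemma 1)

We turn to Theorem 2. By (A) we may assume that $\Gamma$ is finitely generated. The stabilizer of a point of $|C|$ preserves the spherical residue formed by the chambers containing that point, so it has asymptotic dimension $\le m$. Let $x$ be the centre of a chamber. In view of (C) and (D), we need to show that $\operatorname{asdim}\Gamma_R\le m$ for all $R$.

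In a locally finite building, $\Gamma_R$ is a finite union of cosets of a stabilizer. In general it contains products of many different stabilizers, and their number grows with $R$. The next two lemmas give a bound that does not grow.

**Lemma 2.**
*For every $R$, only finitely many numbers $\le R$ are of the form $\operatorname{rad}F$, where $F$ is a finite non-empty set of chamber centres of $|C|$.*

Proof. Suppose that $\operatorname{rad}F\le R$. Choose a chamber $B$ whose realization contains the circumcentre of $F$, and let $\pi$ be the folding map based at $B$. Every $y\in|C|$ lies in an apartment containing $B$. Hence $d(p,y)=d(\pi(p),\pi(y))$ for all $p\in|B|$, and
$$\operatorname{rad}F=\min_{p\in|B|}\ \max_{y\in F}d(p,y)=\min_{p\in|1|}\ \max_{y\in\pi(F)}d(p,y),$$
where $|1|$ is the identity chamber of $|W|$. The right-hand side depends only on $\pi(F)$. This is a subset of the finite set of chamber centres of $|W|$ at distance $\le R$ from $|1|$. QED(Lemma 2)

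**Lemma 3.**
*Let a finitely generated group $\Gamma$ act isometrically on a complete $CAT(0)$ space $X$, with all point stabilizers of asymptotic dimension $\le m$. Let $x\in X$ and $R\ge0$. Suppose that only finitely many numbers $\le R$ are of the form $\operatorname{rad}F$ with $F\subseteq\Gamma x$ finite and non-empty. Then $\operatorname{asdim}\Gamma_R\le m$.*

Proof. Let $\rho_1<\dots<\rho_J$ be these numbers. All colourings in this proof use the same $m+1$ colours. For $g\in\Gamma_R$ and $a\ge0$ put
$$F_a(g)=\{hx\mid h\in\Gamma_R,\ d_\Gamma(g,h)\le a\}.$$
This is a finite non-empty subset of the closed $R$-ball around $x$. Its radius is therefore one of the $\rho_j$, and is non-decreasing in $a$. Let $z_a(g)$ be its circumcentre.

We first show that the fibres of $z_a$ have asymptotic dimension $\le m$ uniformly:

$$\text{for all }a,s\text{ there is }D(a,s)\text{ such that every fibre of }z_a\text{ has an }(s,D(a,s))\text{-colouring.}\tag{2}$$

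The set $g^{-1}F_a(g)$ lies in the finite set $\{hx\mid d_\Gamma(1,h)\le a\}$. Hence $g^{-1}z_a(g)$ belongs to a finite set $P_a\subseteq X$ that does not depend on $g$. The fibre over $z$ is thus contained in
$$T_z=\{g\in\Gamma\mid g^{-1}z\in P_a\}.$$
This is a finite union of cosets $\operatorname{Stab}(z)g$. It lies in a bounded neighbourhood of $\operatorname{Stab}(z)$, so $\operatorname{asdim}T_z\le m$. Since $T_{gz}=gT_z$, every non-empty $T_z$ is isometric to one of the finitely many sets $T_p$, $p\in P_a$. This proves (2).

Fix $r>0$. Starting from $a_1=0$ and $E_0=0$, define successively for $j=1,\dots,J$
$$s_j=E_{j-1}+2r,\qquad a_{j+1}=a_j+s_j,\qquad E_j=D(a_j,s_j)+2E_{j-1}+2r,$$
and put
$$Y_j=\{g\in\Gamma_R\mid \operatorname{rad}F_{a_j}(g)=\operatorname{rad}F_{a_{j+1}}(g)=\rho_j\}.$$

The sets $Y_j$ cover $\Gamma_R$. Indeed, given $g$, take the least $j$ with $\operatorname{rad}F_{a_{j+1}}(g)\le\rho_j$. It exists because $j=J$ qualifies. Then $\operatorname{rad}F_{a_j}(g)\ge\rho_j$, trivially if $j=1$ and by minimality otherwise. Monotonicity gives $g\in Y_j$.

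Suppose that $g,h\in Y_j$ and $d_\Gamma(g,h)\le s_j$. Both $F_{a_j}(g)$ and $F_{a_j}(h)$ are contained in $F_{a_{j+1}}(g)$, and all three sets have radius $\rho_j$. By (1), $z_{a_j}(g)=z_{a_j}(h)$. So each $s_j$-component of $Y_j$ lies in a single fibre of $z_{a_j}$. Applying (2) to each component, we obtain an $(s_j,D(a_j,s_j))$-colouring of $Y_j$.

We merge these colourings as in the finite union theorem of [BD1]. Suppose that $Y=Y_1\cup\dots\cup Y_{j-1}$ has an $(r,E_{j-1})$-colouring, and extend it to $Y_j\setminus Y$ by the colouring just found. Consider a monochromatic $r$-chain in $Y\cup Y_j$. Every run of consecutive terms in $Y$ has diameter $\le E_{j-1}$. If there are terms outside $Y$, they therefore form a monochromatic $s_j$-chain in $Y_j$, and every other term is within $E_{j-1}+r$ of one of them. In either case the chain has diameter $\le E_j$.

By induction, $\Gamma_R$ has an $(r,E_J)$-colouring. QED(Lemma 3)

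This completes the proofs of Theorem 2, the Claim and Theorem 1. The equivalence of conditions 1 and 2 also holds for finitely generated subgroups of connected Lie groups. One constructs $\sigma$ from the adjoint representation. Its kernel is central, so the groups $U$ in the Claim are again nilpotent.

We now prove Theorem 3. In positive characteristic the asymptotic dimension is finite [GTY], so we may assume that $\Gamma\le SL_N(\mathbb Z[t,1/f])$. This time we keep only $v_0$ and the valuations $v_i$ for which $p_i$ is non-constant. Call this set $\mathcal V$.

Following [GHW], let $\lambda(g)$ be the maximum of $-v(b)$ over all $v\in\mathcal V$ and all entries $b$ of $g$ and $g^{-1}$. Then $\lambda(g^{-1}h)$ is a pseudometric on $\Gamma$. By the elementary divisor theorem, it makes the orbit map to the product of the buildings of $\mathcal V$ a quasi-isometric embedding. By (D), $(\Gamma,\lambda)$ has some finite asymptotic dimension $e$. Put $S_R=\{g\in\Gamma\mid\lambda(g)\le R\}$.

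**Lemma 4.**
*Let $R\ge0$.*

*(a) There is a homomorphism $\Phi$ from $\Gamma$ onto a group of finite asymptotic dimension that is injective on $S_R$.*

*(b) For every finite $F\subseteq\Gamma\setminus S_R$ there is a homomorphism $\theta$ from $\Gamma$ to a finite group with $\theta(F)\cap\theta(S_R)=\emptyset$.*

Proof. The entries of elements of $S_R$ lie in
$$V_R=\{b\in\mathbb Q[t,1/f]\mid v(b)\ge-R\text{ for all }v\in\mathcal V\}.$$
This $\mathbb Q$-vector space is finite-dimensional, since its elements have a common denominator and numerators of bounded degree. The points $\tau\in\mathbb Z^k$ with $f(\tau)\ne0$ are Zariski dense. So on any finite-dimensional subspace of $\mathbb Q[t,1/f]$, evaluation at a suitable finite set of such points is injective.

Applied to $V_R$, this gives a homomorphism to a finite product of groups $SL_N(\mathbb Z[1/f(\tau)])$ that is injective on $S_R$. These groups have finite asymptotic dimension by the Claim, because finitely generated unipotent subgroups of $SL_N(\mathbb Q)$ have Hirsch length $\le N(N-1)/2$. This proves (a).

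For (b) it suffices to treat $F=\{g\}$ and then take a product. As $S_R=S_R^{-1}$, we may assume that some entry $b$ of $g$ is not in $V_R$. Choose finitely many evaluations that are jointly injective on $V_R+\mathbb Qb$. Some integer linear combination $\psi$ of them vanishes on $V_R$ but not at $b$. Let $\theta$ be the reduction of these evaluations modulo a prime dividing neither the numbers $f(\tau)$ nor the numerator of $\psi(b)$. An equality $\theta(g)=\theta(h)$ with $h\in S_R$ would make $\psi(b)$ vanish modulo this prime. QED(Lemma 4)

Let $0<r_0\le r_1\le\dots$ be given, and put $r=r_e$. We will divide $\Gamma$ into pieces and cut each piece along walls whose position depends on the piece. A device of this kind was used for $\bigoplus\mathbb Z$ in [Y]. The case $\mathbb Z\wr\mathbb Z$ of Theorem 3 is due to Zhu and Wu [ZW].

Let $\mu>0$ bound $\lambda$ on the $d_\Gamma$-ball of radius $r$ around $1$. Choose two colourings of $(\Gamma,\lambda)$ with $e+1$ colours: a $(\mu,R)$-colouring $\chi$, and then a $(2R,R')$-colouring $\chi'$ with $R'\ge R$. The $\mu$-components (for $\lambda$) of the colour classes of $\chi$ are the *pieces*. Pick a point $g_P$ in each piece $P$.

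Take $\Phi\colon\Gamma\to\Lambda$ injective on $S_{R'}$, as in Lemma 4(a), and give $\Lambda$ a word metric for which $\Phi$ is $1$-Lipschitz. Only finitely many elements of $S_{R'}$ map into a given ball of $\Lambda$. Therefore

$$\text{sets of }\lambda\text{-diameter}\le R'\text{ with uniformly bounded }\Phi\text{-images are uniformly }d_\Gamma\text{-bounded.}\tag{3}$$

Put $m=\operatorname{asdim}\Lambda$, $M=(e+1)(m+1)^2$ and $\ell=r_{e+M}$. By Lemma 4(b) there is a homomorphism $\theta$ to a finite group $Q$ such that
$$d_\Gamma(1,g)\le\ell\ \text{ and }\ \theta(g)\in\theta(S_{2R})\quad\Longrightarrow\quad g\in S_{2R}.\tag{4}$$
Number the elements of $Q$ from $1$ to $|Q|$. For $g$ in a piece $P$, let $c(g)$ be $3\ell$ times the number of $\theta(g_P)$. Cover $\Lambda$ by non-empty sets $\Lambda_0,\dots,\Lambda_m$ with uniformly bounded $(6|Q|+1)\ell$-components. Define
$$\varphi_j(g)=d_\Lambda(\Phi(g),\Lambda_j),\qquad Z_j=\{g\in\Gamma\mid c(g)\le\varphi_j(g)\le c(g)+\ell\}.$$
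From now on components are taken with respect to $d_\Gamma$. We cover $\Gamma$ by sets of two kinds.

1) The $e+1$ sets $\chi^{-1}(i)\setminus\bigcup_jZ_j$. An $r$-component of such a set lies in one piece, so $c$ is constant on it. Choose $j$ so that $\varphi_j$ vanishes at some point of the component. As $r\le\ell$, an $r$-chain cannot jump over the interval $[c,c+\ell]$ of values of $\varphi_j$. Hence $\varphi_j<c\le3\ell|Q|$ on the whole component. Its $\Phi$-image then lies within $3\ell|Q|$ of a single $(6|Q|+1)\ell$-component of $\Lambda_j$. By (3), these $r$-components are uniformly bounded.

2) The $M$ sets $Z_j\cap\chi'^{-1}(i)\cap\Phi^{-1}(\Lambda_{j'})$. Let $g,h\in Z_j$ lie in pieces $P,P'$, with $d_\Gamma(g,h)\le\ell$. Then $|c(g)-c(h)|\le2\ell$, so $\theta(g_P)=\theta(g_{P'})$. It follows that
$$\theta(g^{-1}h)=\theta(g^{-1}g_P)\,\theta(g_{P'}^{-1}h)\in\theta(S_{2R}),$$
and (4) gives $\lambda(g^{-1}h)\le2R$. An $\ell$-component of one of our sets therefore has $\lambda$-diameter $\le R'$, by the choice of $\chi'$. Its $\Phi$-image lies in an $\ell$-component of $\Lambda_{j'}$. By (3), these $\ell$-components are uniformly bounded.

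Listing the sets of the first kind as $Y_0,\dots,Y_e$ and those of the second kind as $Y_{e+1},\dots,Y_{e+M}$ proves Theorem 3.

Lemma 3 is not specific to buildings, and it yields the following extension of Theorem 2.

**Theorem 4.**
*Let a countable group $\Gamma$ act by simplicial isometries on a piecewise Euclidean $CAT(0)$ simplicial complex $X$ with finitely many isometry types of simplices. If all point stabilizers have asymptotic dimension $\le m$, then $\operatorname{asdim}\Gamma\le m+\operatorname{asdim}X$.*

Proof. By (A), (C) and Lemma 3, it suffices to prove the analogue of Lemma 2 for finite sets $F$ of vertices. Suppose that $\operatorname{rad}F\le R$, and let $\Delta$ be a simplex containing the circumcentre. The distances $d(p,y)$, for $p\in\Delta$ and $y\in F$, are bounded in terms of $R$ and $X$. By [I.7.19–7.28, BH] they are realized by broken lines with a bounded number of segments, each lying in a simplex.

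So $d(p,y)$ is the minimum, over sequences of simplices $\Delta=\Delta_1,\dots,\Delta_j\ni y$ of bounded length, of the length of a shortest broken line from $p$ to $y$ following the sequence. As a function of $p$ on the model simplex of $\Delta$, this length depends only on the shapes of the $\Delta_i$, the gluings of consecutive ones, and the position of the vertex $y$ in $\Delta_j$. There are finitely many such data. Hence there are finitely many possible functions $d(\cdot,y)|_\Delta$, and finitely many possible values of $\operatorname{rad}F=\min_{p\in\Delta}\max_{y\in F}d(p,y)$. QED(Theorem 4)

Wright proved that $\operatorname{asdim}X\le\dim X$ for $CAT(0)$ cube complexes [Wr]. For any action on such a complex, Theorem 4 applied to the barycentric subdivision thus gives $\operatorname{asdim}\Gamma\le m+\dim X$. Bounds in terms of stabilizers were known for trees [BD2] and for locally finite cube complexes [Corollary 6.3, H].

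For cocompact actions with finitely generated stabilizers, such bounds are stated in [Be] and [Theorem 3, BD3] for arbitrary simply connected complexes. We do not use those statements. They would not apply to our actions, and they need an additional hypothesis: $\mathbb Z^2$ acts cocompactly on the join of two simplicial lines, which is bounded and contractible, and all stabilizers are cyclic.

The closest precursor of Theorem 1 is the work of Matsnev [Mat]. Under a rank condition on unipotent subgroups, his main theorem asserts a proper action on a finite product of symmetric spaces and buildings. Douba [Dou] constructs such an action for groups without unipotents. Properness in these statements is the topological notion. Since the buildings can be locally infinite, it does not force the sets $\Gamma_R$ to be finite, and these are the sets that Lemma 3 controls.

By Theorem 1, a finitely generated linear group of infinite asymptotic dimension contains $\mathbb Z^a$ for every $a$. In the familiar examples, such as $\mathbb Z\wr\mathbb Z$ and $SL_3(\mathbb Z[t])$, a single abelian subgroup is responsible. We do not know whether this is always so.

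**Question.** Does every finitely generated linear group of infinite asymptotic dimension contain a free abelian group of infinite rank?

**References**

[AB] Abramenko P., Brown K. S., Buildings: theory and applications, Graduate Texts in Mathematics 248, Springer, 2008.

[AS] Alperin R. C., Shalen P. B., Linear groups of finite cohomological dimension, Invent. Math. 66 (1982), 89–98.

[Be] Bell G., Asymptotic properties of groups acting on complexes, Proc. Amer. Math. Soc. 133 (2005). arXiv: math/0212032.

[BD1] Bell G., Dranishnikov A., On asymptotic dimension of groups, Algebr. Geom. Topol. 1 (2001), 57–71.

[BD2] Bell G., Dranishnikov A., On asymptotic dimension of groups acting on trees, Geom. Dedicata 103 (2004), 89–101.

[BD3] Bell G., Dranishnikov A., A Hurewicz-type theorem for asymptotic dimension and applications to geometric group theory, Trans. Amer. Math. Soc. 358 (2006), 4749–4764.

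[BH] Bridson M. R., Haefliger A., Metric spaces of non-positive curvature, Springer, 1999.

[CG] Carlsson G., Goldfarb B., On homological coherence of discrete groups, J. Algebra 276 (2004), 502–514.

[D] Davis M. W., Buildings are CAT(0), in "Geometry and Cohomology in Group Theory", LMS Lecture Notes 252, Cambridge Univ. Press, 1998, 108–123.

[Dou] Douba S., Proper CAT(0) actions of unipotent-free linear groups. arXiv: 2107.09490.

[Dr] Dranishnikov A., Asymptotic topology, Russian Math. Surveys 55 (2000), 1085–1129.

[DrS] Dranishnikov A., Smith J., Asymptotic dimension of discrete groups, Fund. Math. 189 (2006), 27–34.

[DS] Dymara J., Schick T., Buildings have finite asymptotic dimension, Russ. J. Math. Phys. 16 (2009), 409–412.

[GHW] Guentner E., Higson N., Weinberger S., The Novikov conjecture for linear groups, Publ. Math. IHÉS 101 (2005), 243–268.

[GTY] Guentner E., Tessera R., Yu G., A notion of geometric complexity and its application to topological rigidity, Invent. Math. 189 (2012), 315–357. arXiv: 1008.0884.

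[H] Hagen M. F., Weak hyperbolicity of cube complexes and quasi-arboreal groups. arXiv: 1101.5191.

[Ji] Ji L., Asymptotic dimension and the integral K-theoretic Novikov conjecture for arithmetic groups, J. Differential Geom. 68 (2004), 535–544.

[Mat] Matsnev D., The Baum–Connes conjecture and proper group actions on affine buildings. arXiv: math/0703923.

[Sap] Sapir M., A Higman embedding preserving asphericity, J. Amer. Math. Soc. 27 (2014), 1–42.

[Wr] Wright N., Finite asymptotic dimension for CAT(0) cube complexes, Geom. Topol. 16 (2012), 527–554.

[Y] Yamauchi T., Asymptotic property C of the countable direct sum of the integers, Topology Appl. 184 (2015), 50–53.

[ZW] Zhu J., Wu Y., Asymptotic property C of the wreath product $\mathbb Z\wr\mathbb Z$, preprint.
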